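# Semifinite quantum homogeneous spaces and the reflection equation algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The orbits of the reflection equation algebra are quantum homogeneous spaces of type I. We prove a converse for the $q$-deformation $G_q$ of any simply connected compact simple Lie group. If $G_q$ acts ergodically on a von Neumann algebra which is not of type III, then up to Morita equivalence this algebra contains a quantum orbit, possibly twisted by a diagram involution. In rank at least two, either the space fibres over a quantum flag manifold, or the orbit has finite index. Nothing is assumed about the centre, the fusion rules or the growth of multiplicities.

## Introduction and statement of the main results

By the theorem of Kirillov, Kostant and Souriau, a symplectic homogeneous space of a compact simple Lie group is a coadjoint orbit. For $SU(N)$, it is a space of Hermitian matrices with prescribed spectrum.

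De Commer and Moore [DCMo24] studied the quantum version of these orbits, the central quotients of the reflection equation algebra $\mathcal O_q(H(N))$. They showed that these are of type I and obey a law of inertia. The irreducible representations were classified in [Mo25]. The type I property matters because it is the input for De Commer's construction of non-compact quantum groups from compact ones [DC11, DC13].

This leads to the question of which quantum homogeneous spaces have that property. We study it under the much weaker hypothesis that the von Neumann algebra contains a non-zero finite projection. For compact groups this hypothesis always holds [HLS81], but for quantum groups it does not [Wan99].

Fix $0<q<1$ and a simply connected compact simple Lie group $G$, with maximal torus $T$ and simple roots $\alpha_i$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$. On a space graded by weights, $k_\omega$ denotes the operator acting by $q^{(\omega,\mu)}$ in weight $\mu$, and $k_i=k_{\alpha_i}$.

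**Definition.** Let $C=\bigoplus_{\beta\in\Lambda}\mathbb Cu_\beta$ be a twisted group $*$-algebra of a subgroup $\Lambda$ of the weight lattice. Let $\tau$ be the linear map equal to $-1$ on $\Lambda$ and to $1$ on $\Lambda^\perp$. A *twisting datum* is a self-adjoint matrix $\epsilon$ of central elements $\epsilon_{ij}\in C$ of weight $\alpha_i-\alpha_j$, with $\epsilon_{ij}=0$ unless $\tau\alpha_i=\alpha_j$. It is *non-degenerate* if no row vanishes. In that case $\tau$ is an automorphism of the Dynkin diagram.

An *$\epsilon$-module* is a pre-Hilbert space $H$, graded by weights, with a graded $*$-representation of $C$ and adjointable $C$-linear operators $e_i$ of weight $\alpha_i$. These must satisfy the quantum Serre relations and
$$
e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i=\frac{\delta_{ij}-\kappa_{ij}}{1-q_i^2},\qquad \kappa_{ij}=\epsilon_{ij}k_ik_j. \tag{0.1}
$$
A weight vector killed by all $e_i$ is *singular*, and the submodule it generates is a *highest weight module*.

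For $C=\mathbb C$ and $\epsilon=1$, these are the relations of the quantized enveloping algebra $U_q$, whose generators we write as $E_i,K_\omega$. As in [DCMo24], its coproduct is $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$. It acts on the $C$-linear maps between two $\epsilon$-modules by
$$
E_i\rhd a=e_ia-k_iak_i^{-1}e_i,\qquad E_i^*\rhd a=e_i^*a-k_iak_i^{-1}e_i^*,\qquad K_\omega\rhd a=k_\omega ak_\omega^{-1}. \tag{0.2}
$$
Let $L(H,H')$ be the locally finite part of this action. For a highest weight module $H_0$, we call $L(H_0)=L(H_0,H_0)$, and also its von Neumann completion, a *quantum orbit*.

For $G=SU(N)$ and $C=\mathbb C$, the non-degenerate highest weight modules are, up to scaling, the irreducible big cell representations of rank $N$ of [DCMo24], and $\mathcal O_q(H(N))$ maps into $L(H_0)$. The case $C=\mathbb C$ for general $G$ comes from [DC13]. Twists by diagram involutions, and their relation with quantum symmetric spaces, appear in [DCMa20].

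In the following theorems, $G_q$ acts ergodically on a von Neumann algebra $M$. The first is proved as Theorem 2.2.

**Theorem 1.** *The semifinite part of $M$ and the atomic part of $M^T$ have the same unit. Consequently, the semifinite part of $M$ is a direct sum of amplified noncommutative tori.*

We call these summands the *leaves* of $M$. The next result provides each leaf with a moment map. It combines Propositions 3.2–3.4.

**Theorem 2.** *Each leaf is faithfully represented on an $\epsilon$-module, for some twisting datum $\epsilon$, in such a way that the action of $U_q$ is given by (0.2). Up to equivariant Morita equivalence, $M$ contains a quantum orbit $B$ for this datum, and $pMp=pBp$ for some non-zero projection $p\in B$. If $\epsilon$ is non-degenerate, the leaf is of type I. Otherwise $B$ contains a quantum flag manifold.*

A quantum flag manifold will always mean the quotient of $G_q$ by a proper Levi subgroup. Our main result follows from the above and Theorem 4.5.

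**Theorem 3.** *If $G$ has rank at least two, then at least one of the following holds.*

1. *$M$ is of type III.*
2. *Up to equivariant Morita equivalence, $M$ contains a quantum flag manifold.*
3. *Up to equivariant Morita equivalence, $M$ contains a non-degenerate quantum orbit with finite index.*

*In the third case $M$ is of type I, it is a finite sum of leaves, and each irreducible representation $V$ occurs in $M$ with multiplicity $O(\dim V)$.*

We do not classify the actions in the first two cases. The alternative resembles the structure theorem of Nevo and Zimmer for stationary actions [NZ02], although the proofs are unrelated.

Earlier classifications of ergodic actions concern $SU_q(2)$, where there is one for every suitably weighted graph [BDV06, DCY], or they prescribe the fusion rules [Hos25]. We borrow several ideas. The approximation by symbols is the quantum Berezin transform of [INT06]. The random walk in Section 2 is a von Neumann algebraic form of the graphs of [DCY], and the asymptotics of the tower used there go back to [PP86]. The relations in Lemma 4.3 and their coproduct are those of [DC13].

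Section 1 collects preliminaries. Section 2 proves Theorem 1, Section 3 proves Theorem 2, and Section 4 proves the rigidity in higher rank.

We finish with some notation. We write $\omega_i$ for the fundamental weights, $\rho=\sum\omega_i$, and $[s]=(q^{-s}-q^s)/(q^{-1}-q)$. The irreducible representation $V_\mu$ has unit highest weight vector $v_\mu$. The subgroup $\mathbb S_i\cong SU_{q_i}(2)$ corresponds to $\alpha_i$, its torus is $T_i$, and $\mathbb L_i$ is generated by $\mathbb S_i$ and $T$. Averaging over $\mathbb S_i$ is written $\mathbb E_i$.

## 1. Preliminaries

### 1.1. Amplifications

We refer to [Boc95, BDV06, DCY] for this material. Let $G_q$, $\mathbb S_i$ or $\mathbb L_i$ act on $M$, with faithful normal invariant state $\varphi$ and modular group $\sigma$. An element $a$ has *level* $s$ if $\sigma_t(a)=s^{it}a$. It is *homogeneous* if it has a level and a weight. The action of $E_i$ multiplies levels by $q_i^{-2}$.

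For an ergodic action of $G_q$, the spectral subspaces are finite-dimensional. Their sum $\mathcal A$ is spanned by homogeneous elements. We let $\mathcal A_i\supseteq\mathcal A$ be the span of all homogeneous $\mathbb S_i$-finite elements of $M$.

For a finite-dimensional unitary representation $V$, the *amplification* $M_V=\operatorname{End}(V)\otimes M$ carries an action with invariant functional
$$\varphi_V=\operatorname{Tr}(K_{-2\rho}\,\cdot)\otimes\varphi .$$
Let $\operatorname{Mor}(V,W)$ be the space of invariant elements of $\operatorname{Hom}(V,W)\otimes M$. Equivalently, these are the equivariant maps $V\to W\otimes M$.

The partial trace $\operatorname{tr}_V=\operatorname{Tr}(K_{2\rho}\,\cdot)\otimes\mathrm{id}$ sends morphisms to morphisms. By Schur's lemma,
$$
(\mathrm{id}\otimes\varphi)(x)\text{ is scalar, for $V$ irreducible and }x\in\operatorname{Mor}(V,V). \tag{1.1}
$$
In particular $\varphi_V=\varphi\circ\operatorname{tr}_V$ on $\operatorname{Mor}(V,V)$.

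The ergodic actions Morita equivalent to an ergodic $M$ are the corners $PM_VP$, with $P$ a minimal projection in $\operatorname{Mor}(V,V)$. We always choose such projections fixed by the modular group. They have full central support.

### 1.2. Symbols

The *leading term* of $\zeta\in V_\mu\otimes W$ is $(v_\mu^*\otimes1)\zeta$. A singular vector is determined by its leading term, also when $W$ is an $\epsilon$-module. If $W$ is a locally finite $U_q$-module, then any given weight vector of $W$ is the leading term of a singular vector once $\mu$ is sufficiently dominant.

Thus an element $a\in M$ of weight $\nu$ which generates a finite-dimensional module is, for large $\mu$, the *symbol*
$$a=(v_\mu^*\otimes1)\,y_\mu(a)\,(v_{\mu+\nu}\otimes1)$$
of a unique $y_\mu(a)\in\operatorname{Mor}(V_{\mu+\nu},V_\mu)$.

**Lemma 1.1.** *Let $G=SU(2)$, and let $v_m=v_{m,0},\dots,v_{m,m}$ be the standard orthonormal basis of $V_m$. Then*
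$$y_m(a)(v_{m+\nu}\otimes1)=\sum_jc_{m,j}\,v_{m,j}\otimes E^j\rhd a,$$
*where $c_{m,0}=1$ and each $q^{-mj}|c_{m,j}|$ has a positive limit as $m\to\infty$. If $\nu=0$, then $\|y_m(a)-1\otimes a\|_2\to0$ for the normalised states.*

*Proof.* We have $Ev_{m,j}=\gamma_jv_{m,j-1}$, where $\gamma_j^2=q^{m-2j+1}[j][m-j+1]$ has a positive limit for $j\ge1$. Singularity means $c_{m,j+1}\gamma_{j+1}=-q^{m-2j}c_{m,j}$, which gives the first claim.

Let $\nu=0$. Applying $E^*\otimes1+K\otimes E^*$ repeatedly shows that $y_m(a)(v_{m,j}\otimes1)-v_{m,j}\otimes a\to0$ for each $j$. By (1.1), all columns of $y_m(a)$ have the same $2$-norm. The state gives weight at most $q^{2j}$ to the $j$-th column, so dominated convergence applies. ∎

### 1.3. Rank one

Let $G=SU(2)$ and $C=\mathbb C$. Let $H$ be a highest weight module of highest weight $n$, and call $X=\epsilon q^{2n}$ its *parameter*. The algebra $L(H)$ contains only the $V_{2j}$, each at most once, with highest weight vector $(E\rhd k^{-1})^j$. It is therefore generated by $U_q\rhd k^{-1}$, and it is a matrix algebra or a Podleś sphere. We use the following facts; see [Pod87] and [DCMo24, §§2.2, 5.1].

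**(R1)** If $X\ge0$, the von Neumann completion of $L(H)$ is $B(\overline H)$.

**(R2)** If $X<0$, the completion is $B(\overline H)\oplus B(\overline{H'})$, where $H'$ has parameter $q^{-4}X^{-1}$. The second summand gives an equivariant isomorphism $L(H)\cong L(H')$ under which $k^{-1}$ becomes negative. The invariant state sends $k^{-1}$ to $(q^{-n-1}+\epsilon q^{n+1})/[2]$.

For general $G$, fix a reduced word $i_1,\dots,i_l$ for the longest element of the Weyl group. Let $\lambda_i$ be the regular representation of $C(\mathbb S_i)$.

**Proposition 1.2.** *The representation $\lambda_{i_1}*\dots*\lambda_{i_l}$ extends to a faithful normal representation of $L^\infty(G_q)$.*

*Proof.* By [RY01, Theorem 5.2] this holds for $\int_T\mathbf s_{i_1}*\dots*\mathbf s_{i_l}*\chi_t\,dt$, where the $\mathbf s_i$ are Soibelman's elementary representations and the $\chi_t$ are the characters. Now $\lambda_i$ is a multiple of $\int_{T_i}\mathbf s_i*\chi_t\,dt$, and $\chi_t*\mathbf s_i\cong\mathbf s_i*\chi_{s_i(t)}$. After all characters are moved to the right, the circles which occur generate $T$. ∎

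## 2. Semifinite summands

### 2.1. Actions of $SU_q(2)$

In this subsection $G=SU(2)$. The action need not be ergodic, but $M$ has separable predual. We write $\mathbb E$ for averaging.

**Proposition 2.1.** *Let $z\ne0$ be a $T$-invariant central projection with $zM$ semifinite. There are an amplification $R$ of $M$, an element $r\in R$ with $rz\ne0$, and $c>0$, such that $x\mapsto c\,\mathbb E(x)-r^*xr$ is completely positive on $R^T$.*

*Proof.* Put $R_n=\operatorname{End}(V_1^{\otimes n})\otimes M$, with new factors added on the left, and let $N_n$ be its fixed point algebra. Then $N_n\subseteq N_{n+1}$. Let $\varphi$ be the product state on $R_\infty=(\bigcup R_n)''$, and let $\mathbb F_n$ be the $\varphi$-preserving expectation onto $N_n$. On $N_{n+1}$ it equals $[2]^{-1}\operatorname{tr}_{V_1}$, so
$$\mathbb F_n(x)\ge[2]^{-2}x,\qquad 0\le x\in N_{n+1}. \tag{2.1}$$

The highest weight of $V_1^{\otimes n}$ defines commuting operators $\mu_n\in N_n$. They form a nearest neighbour walk on $\mathbb N$ whose upward probabilities exceed $q^{-1}/[2]>1/2$. Hence $\mu_n\to\infty$, and Lemma 1.1 gives
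$$1\otimes M^T\subseteq N_\infty:=\Big(\bigcup N_n\Big)''. \tag{2.2}$$

*Step 1: relative densities.* Put
$$\nu^\infty=(1-q^2)\sum_{j\ge0}q^{2j}\delta_{2j\log q}.$$
Call a non-zero finite measure $\nu$ on $\mathbb R$ *centred* if
$$\sup\{s:\nu([s,\infty))\ge\tfrac12(1-q^2)\nu(\mathbb R)\}=0 .$$
Each such measure has a unique centred translate. We give measures the norm dual to the bounded Lipschitz norm. Centring is continuous at $\nu^\infty$, which is itself centred.

On $zM$ we have $\sigma_t=\operatorname{Ad}D^{it}$, with $D$ unique up to the centre. Require the conditional law of $\log D$ over the centre to be centred. Then $D$ is unique, and therefore $T$-invariant. Put $D_n=(K^{-1})^{\otimes n}\otimes D$.

The algebra $N_nz$ is the range of a faithful normal expectation on $R_nz$, so it is semifinite [Tom59]. Therefore
$$D_n=d_n\Delta_n,$$
where $d_n$ is affiliated with $N_n$ and $\Delta_n$ with $(N_n'\cap R_n)z$. Applying $\mathbb F_n$ to the spectral measure of $\log\Delta_n$ gives a field $\nu_n$ of subprobability measures over the centre $Z(N_n)$. We make the factorisation unique by requiring $\nu_n$ to be centred wherever it is non-zero. Uniqueness implies
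$$v\Delta_n=\Delta_{n'}v \tag{2.3}$$
for each partial isometry $v\in\operatorname{Mor}(V_1^{\otimes n},V_1^{\otimes n'})$ which is an eigenvector of the modular group.

*Step 2: with positive probability, $\nu_n$ stays close to $\nu^\infty$.* Fix a small $\delta>0$, depending only on $q$. Let $b_n\in Z(N_n)$ be the projection on which $\|\nu_n-\nu^\infty\|\ge\delta$. These projections commute.

Let $p\ne0$ be a spectral projection of $\log D$ for an interval of length $\delta'$. The operators $d_n$, $\mu_n$ and $\mathbb F_n(p)$ commute. On $p$, the operator $\log D_n$ is within $\delta'$ of a translate of $\log(K^{-1})^{\otimes n}$. The conditional law of the latter is within $O(q^{2\mu_n})$ of a translate of $\nu^\infty$. So for $\delta'$ small and $m$ large, $b_n$ vanishes wherever $\mathbb F_n(p)>1-\delta'$ and $\mu_n\ge m$.

Let $x$ be the product of $p$ with the projection $\{\mu_n\ge m\text{ for all }n\ge m\}$. It is a non-zero projection, and it lies in $N_\infty$ by (2.2). Put $X_n=\mathbb F_n(x)$ and $Y_n=X_n-X_n^2$. Then $\varphi(Y_n)\to0$ and $\mathbb F_n(Y_{n+1})\le Y_n$. For $n\ge m$ we have $b_nX_n\le1-\delta'$, so $b_nY_n\ge\delta'b_nX_n$.

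For $k\ge m$, put $\beta_n=b_n\prod_{k\le j<n}(1-b_j)$. These projections lie in the centralizer, and optional stopping gives
$$\varphi\Big(x\bigvee_{n\ge k}b_n\Big)=\sum_{n\ge k}\varphi(X_n\beta_n)\le\frac1{\delta'}\sum_{n\ge k}\varphi(Y_n\beta_n)\le\frac{\varphi(Y_k)}{\delta'}.$$
Hence $\limsup b_n\ne1$.

Let $g_n\in Z(N_n)$ be the largest projection orthogonal to $b_n$, $b_{n+1}$ and $b_{n+2}$. Outside $g_n$, one of these three events has conditional probability at least $[2]^{-4}$, by (2.1). The conditional Borel–Cantelli lemma gives $\liminf g_n\ne0$.

*Step 3: the tower does not branch under $g_n$.* All identities in this step are understood after multiplication by $g_n$. The operator $w_n=d_{n+1}d_n^{-1}$ is affiliated with $N_n'\cap N_{n+1}$, and
$$K^{-1}\otimes\Delta_n=w_n\Delta_{n+1}.$$
Compare the conditional laws of the logarithms of both sides. The measure $\nu^\infty$ has a finitely supported convolution inverse. So the conditional law of $\log w_n$ is within $O(\delta)$ of
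$$(q^{-1}\delta_{-\log q}+q\,\delta_{\log q})/[2].$$
Let $f_n^+$ and $f_n^-$ be the projections $\{w_n>1\}$ and $\{w_n<1\}$. Their sum is $1$ by (2.1). The central element $t_n=[2]\mathbb F_n(f_n^+)$ is within $O(\delta)$ of $q^{-1}$. The same statements hold at time $n+1$.

By (2.1), the induced expectation $\mathbb G:f_n^-N_{n+1}f_n^-\to N_nf_n^-$ satisfies $\mathbb G(y)\ge\lambda y$ for $y\ge0$, with $\lambda$ close to $(1+q^2)^{-1}>1/2$. Apply this to a projection and to its complement. It follows that the idempotent $\mathrm{id}-\mathbb G$ has norm at most $2(1-\lambda)<1$ on self-adjoint elements. Hence
$$f_n^-N_{n+1}f_n^-=N_nf_n^-,$$
and likewise at time $n+1$.

Let $\mathsf e\in N_{n+2}$ be the Jones projection on the two new factors. By (2.3) we have $w_{n+1}w_n\mathsf e=\mathsf e$, so $f_{n+1}^-\mathsf e=f_n^+\mathsf e$. The projection $\mathsf e'=[2]t_n^{-1}f_n^+\mathsf ef_n^+$ is equivalent to $\mathsf e$, through a partial isometry commuting with $N_n$, and it lies under $f_{n+1}^-$. Thus $\mathsf e'=yf_{n+1}^-$ for a projection $y\in N_{n+1}$. Applying $\mathbb F_{n+1}$ gives $y=t_n^{-1}([2]-t_{n+1})^{-1}f_n^+$, which forces $y=f_n^+$. Since $\mathsf eN_{n+2}\mathsf e=N_n\mathsf e$, we obtain
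$$f_{n+1}^-f_n^+=\mathsf e',\qquad f_n^+N_{n+1}f_n^+=N_nf_n^+,\qquad t_{n+1}f_n^+=([2]-t_n^{-1})f_n^+. \tag{2.4}$$

*Step 4: an infinite ray.* The $f_n^\pm$ and the centres $Z(N_n)$ all commute. They define a classical sequence of random signs, with positive drift on $g_n$. So for some $k$ the following event $\Omega$ has positive probability: all $g_n$ with $n\ge k$ hold, and the partial sums of the signs from time $k$ are non-negative and unbounded.

Let $P_0\in Z(N_k)$ be the support of $\mathbb F_k(\Omega)$, and put $P_{j+1}=f^+_{k+j}P_j$. We claim that $P_j\le g_{k+j}$ for all $j$.

Suppose this holds below $j$. Then (2.4) gives $P_jN_{k+j}P_j=N_kP_j$, so $P_j(1-g_{k+j})=c'P_j$ for a central projection $c'\le P_0$ of $N_k$. A sign sequence with non-negative partial sums, stopped when it first reaches $j$, reduces to $j$ plus signs by cancelling pairs $+-$. By (2.4), each cancellation is implemented by a partial isometry commuting with $N_k$. By (2.3), it respects all later $f_n^\pm$ and $g_n$. Hence $c'\Omega=0$, so $c'=0$, proving the claim.

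The projection $P_j$ is orthogonal to all Jones projections on the $j$ new factors. It therefore lies in $\operatorname{End}(V_j)\otimes R$, where $R=R_k$. The recursion in (2.4) converges geometrically to $q^{-1}$. So the expectation $\mathbb F=[j+1]^{-1}\operatorname{tr}_{V_j}$ satisfies $\mathbb F(P_j)\ge c^{-1}P_0$, with $c$ independent of $j$. For positive invariant $y$, and likewise for positive matrices of invariant elements, we get
$$P_jyP_j=\mathbb F(P_j)^{-1}\mathbb F(P_jyP_j)P_j\le c\,\mathbb F(y). \tag{2.5}$$

*Step 5: passage to the limit.* Let $r$ be a weak limit point of $r_j=(v_j^*\otimes1)P_j(v_j\otimes1)$. Use the normalised state on $\operatorname{End}(V_j)\otimes R$. By (1.1), $\varphi(r_j)=\varphi(P_j)$, which is bounded below. Since $P_j\le g_{k+j}$, we also have
$$\varphi((1-z)r_j)\le\delta(1-q^2)^{-1}\varphi(P_j).$$
Thus $rz\ne0$.

Take $SU_q(2)$-finite elements $a_1,\dots,a_s\in R^T$. By Lemma 1.1 and (1.1),
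$$(v_j^*\otimes1)y_j(a_u)-v_j^*\otimes a_u\to0,\qquad \mathbb F\big(y_j(a_u)^*y_j(a_w)\big)\to\mathbb E(a_u^*a_w)$$
in norm. So (2.5) yields the matrix inequality $(r^*a_u^*a_wr)\le c\,(\mathbb E(a_u^*a_w))$. The proposition follows by density. ∎

### 2.2. Ergodic actions

From now on $G$ is arbitrary and the action is ergodic.

**Theorem 2.2.** *Let $z$ be the unit of the semifinite part of $M$. Then $zM^T$ is the atomic part of $M^T$.*

*Proof.* If $p$ is minimal in $M^T$, then $T$ acts ergodically on $pMp$. So $pMp$ is a twisted group von Neumann algebra of a subgroup of the weight lattice. In particular $p\le z$.

For the converse, write $\prec$ for containment of one bimodule in a multiple of another. Let $\mathcal H_i=L^2(M)\otimes L^2(\mathbb S_i)$, where $M$ acts on the left through the coaction and on the right through the first factor.

The largest $M^{T_i}$-$M$-subbimodule of $L^2(M)$ which is $\prec\mathcal H_i$ has the form $eL^2(M)$. By symmetry $e$ is $T_i$-invariant. If $v\in M$ is a partial isometry with a $T_i$-weight, then conjugating intertwiners by $v$ shows that $vev^*\le e$. Such partial isometries generate $M$, so $e$ is central.

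Suppose that $z(1-e)\ne0$, and apply Proposition 2.1 to this projection. The inequality there gives a bounded bimodule map from a finite multiple of $\mathcal H_i$ to $L^2(R)$ which sends $1\otimes1$ to $r$. This forces $er=r$, a contradiction. Therefore $zL^2(M)\prec\mathcal H_i$ as $M^T$-$M$-bimodules, for each $i$. By induction,
$$zL^2(M)\prec\mathcal H_{i_l}\otimes_M\dots\otimes_M\mathcal H_{i_1}.$$

By Proposition 1.2, the right-hand side is $\prec L^2(M)\otimes L^2(G_q)$. This in turn is $\prec$ the coarse bimodule, because the action is ergodic and the Haar state satisfies $h(f^*\cdot f)\le c_fh$ for each matrix coefficient $f$. So the identity bimodule of $zM^T$ is $\prec$ the coarse one, which means that $zM^T$ is atomic. ∎

### 2.3. Leaves

A *leaf* is the central support $z$ in $M$ of a minimal projection $p\in M^T$. The algebra $zM$ is an amplification of $pMp$, which completes the proof of Theorem 1.

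Give $zM$ the $T$-invariant trace for which minimal projections of $zM^T$ have trace $1$. The density $D$ of $\varphi$ is a trace class element of $zM^T$. We call the spectral projection of its largest eigenvalue the *top projection*.

Choose $p$ commuting with $D$. Let $H=H_z$ be the span of the joint eigenvectors of $T$ and $D$ in $L^2(M)p$. We call these vectors homogeneous, and their $D$-eigenvalue their level. Right multiplication by the weight vectors of $pMp$ gives a twisted group algebra $C$, which generates the commutant of $M$. We shall use three properties.

**(L1)** The homogeneous components of $H$ are finite-dimensional. Modulo $C$, only finitely many have level above a given positive number.

**(L2)** On any finite set of components, a homogeneous $C$-linear operator agrees with a homogeneous element of $\mathcal A$. Hence $\mathcal A\zeta=H$ for every homogeneous $\zeta\ne0$, and every homogeneous operator commuting with $\mathcal A$ lies in $C$.

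**(L3)** There is an orthogonal family of $\sigma$-invariant minimal projections of $M^{\mathbb L_i}$ whose sum dominates $z$.

Property (L2) follows from (L1) and the density of $\mathcal A$. Property (L3) holds because $M^{\mathbb L_i}z$ is the range of a normal expectation on the atomic algebra $zM^T$. The same properties hold for amplifications, acting on $V\otimes H$ with density $K_{-2\rho}\otimes D$.

## 3. Moment maps

### 3.1. The twisting datum of a leaf

Fix a leaf $z$.

**Lemma 3.1.** *Up to Morita equivalence, the top projection $p$ is minimal in $M^T$.*

*Proof.* Among all Morita equivalent corners, choose one whose top projection $p$ has least trace. The top projection of $M_{V_\mu}$ is $v_\mu v_\mu^*\otimes p$. It commutes with the $\sigma$-invariant minimal projections of $\operatorname{Mor}(V_\mu,V_\mu)$, so by our choice it lies under a single one, say $P_\mu$. For $a\in\mathcal A^T$ and $\mu$ large, $P_\mu y_\mu(a)P_\mu$ is a multiple of $P_\mu$. Hence $pap\in\mathbb Cp$. ∎

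In this situation we fix a unit weight vector $\xi\in pH$, put $\xi_\mu=v_\mu\otimes\xi$, and keep the notation $P_\mu$.

**Proposition 3.2.** *There is a unique operator $e_i$ on $H$ which has weight $\alpha_i$, multiplies levels by $q_i^{-2}$, and satisfies (0.2) for all $a\in\mathcal A_i$. These operators make $H$ an $\epsilon$-module for a twisting datum $\epsilon$ over $C$.*

*Proof.* If $e_i$ and $\tilde e_i$ are two solutions, then $k_i^{-1}(e_i-\tilde e_i)$ commutes with $\mathcal A$ and changes levels. So it vanishes by (L2). Existence passes to amplifications, by means of $E_i\otimes1+K_i\otimes e_i$, and to their invariant corners. We may therefore assume the situation of Lemma 3.1.

Write $E$ and $q$ for $E_i$ and $q_i$. The main point is the implication
$$a\xi=0\ \Longrightarrow\ (E\rhd a)\xi=0,\qquad a\in\mathcal A_i. \tag{3.1}$$

To prove it, let $V_n$ be the irreducible $\mathbb L_i$-module of highest weight $n\omega_i$. Put $\xi_n=v_n\otimes\xi$ and $\varphi_n=\operatorname{Tr}(K_i^{-1}\cdot)\otimes\varphi$. By (L3), the smallest $\mathbb L_i$-invariant projection $Q_n\ge v_nv_n^*\otimes p$ is minimal among the $\mathbb L_i$-invariant ones, and $Q_{n+1}\le1\otimes Q_n$. The numbers $s_n=\varphi_n(Q_n)$ are at least $q^{-n}\varphi(p)$, so $\liminf s_n/s_{n+1}\le q$.

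Let $a\in\mathcal A_i$ be homogeneous, and let $y_m:V_n\to V_m$ be the $\mathbb S_i$-morphism with symbol $a$. Here $n-m$ is constant. If $\Pi$ is the projection of $V_1\otimes V_m$ onto $V_{m+1}$, then $y_{m+1}$ is the restriction of $\Pi(1\otimes y_m)$. The element
$$x=(1\otimes y_mQ_n)^*(1-\Pi)(1\otimes y_mQ_n)$$
is positive and $\mathbb L_i$-invariant. Since $\operatorname{tr}_{V_1}(1-\Pi)=[m]/[m+1]<q$, the invariant functional takes a value at most $qs_n\|y_m\xi_n\|^2$ on $x$. Compressing $x$ by $Q_{n+1}$ gives
$$s_{n+1}\big(\|y_m\xi_n\|^2-\|y_{m+1}\xi_{n+1}\|^2\big)\le qs_n\|y_m\xi_n\|^2.$$
Suppose that $j$ is the least integer with $(E^j\rhd a)\xi\ne0$. By Lemma 1.1, $\|y_{m+1}\xi_{n+1}\|^2/\|y_m\xi_n\|^2\to q^{2j}$. Hence
$$q^{2j}\ge1-q^2. \tag{3.2}$$

Now suppose that (3.1) fails. Then it fails for a homogeneous $a$. After multiplying $a$ on the left, using (L2), we may assume $a\xi=0$ and $(E\rhd a)\xi=\xi$. For $r\ge2$ we have $(E^r\rhd a)\xi=0$, because $\xi$ has the largest level. By the Leibniz rule, the least $r$ with $(E^r\rhd a^j)\xi\ne0$ is $j$. For large $j$ this contradicts (3.2), which proves (3.1).

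We can now define $e_i(a\xi)=(E_i\rhd a)\xi$. This operator satisfies the first identity of (0.2), and its adjoint exists by (L1) and satisfies the second. It is $C$-linear by uniqueness.

Define $\kappa_{ij}$ by the first equality in (0.1). Then (0.2) gives $\kappa_{ij}a=(K_iK_j\rhd a)\kappa_{ij}$ for $a\in\mathcal A$. By (L2), $\kappa_{ij}=\epsilon_{ij}k_ik_j$ with $\epsilon_{ij}\in C$ of weight $\alpha_i-\alpha_j$.

Suppose that $\epsilon_{ij}\ne0$. Conjugation by $u_\beta$ fixes $\kappa_{ij}$. It also multiplies $\kappa_{ij}$ by a phase times $q^{-(\beta,\alpha_i+\alpha_j)}$. So $\epsilon_{ij}$ is central and $\alpha_i+\alpha_j\in\Lambda^\perp$. As $\alpha_i-\alpha_j\in\Lambda$, we get $\tau\alpha_i=\alpha_j$. It follows that $q_i=q_j$ and $\epsilon_{ij}^*=\epsilon_{ji}$.

Finally, the Serre polynomials are skew-primitive. Evaluated on the $e_i$, they therefore commute with $\mathcal A$ up to a factor $k_\omega$. They change levels, so they vanish by (L2). ∎

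Levels are bounded above, so each $V\otimes H$ is an orthogonal sum of highest weight modules. By (0.1), two singular vectors of the same weight generate isomorphic submodules. The only singular vectors in such a submodule are the $C$-multiples of its generator.

### 3.2. The orbit attached to a leaf

**Proposition 3.3.** *Up to Morita equivalence, the following holds for the submodule $H_0\subseteq H$ generated by $\xi$.*

1. *The set $\mathcal B=\{a\in\mathcal A:aH_0\subseteq H_0\}$ is a $*$-subalgebra, and restriction identifies it with $L(H_0)$.*
2. *Its weak closure $B$ contains $p$, and $pMp=pBp$.*

*Proof.* Start from Lemma 3.1, with $\xi$ of weight zero. Call a singular vector of dominant weight $\nu$ in $W\otimes H$ *represented* if it equals $y\xi_\nu$ for some $y\in\operatorname{Mor}(V_\nu,W)$. By (L2) and §1.2, each weight vector of $W\otimes H$ is, for large $\mu$, the leading term of a represented vector in $V_\mu\otimes W\otimes H$.

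Fix $s>0$, and let $\mu$ be sufficiently dominant. By (L1), each homogeneous singular vector in $V_\mu\otimes H$ whose level is at least $s$ times the largest has the form $uy\xi_\nu$, with $u\in C$. Suppose that it lies in the range of $P_\mu$. Then we can take $y=P_\mu yP_\nu$. This is a multiple of a partial isometry between minimal projections, so it rescales the density by a constant. The vector therefore lies in $C\xi_\mu$.

Let $H_n$ be the submodule generated by $\xi_{n\rho}$. Each singular vector of $V_\rho\otimes H_n$ has a non-zero component in $V_\rho\otimes C\xi_{n\rho}$. Its level is thus within a fixed factor of the largest. By the previous paragraph, there is $n_0$ such that for $n\ge n_0$, the restriction of $P_{(n+1)\rho}$ to $V_\rho\otimes H_n$ is the projection $\Pi$ onto $H_{n+1}$.

Let $\zeta\in W\otimes H$ be singular of weight $n\rho$, with $n\ge n_0$. Let $\iota:H_n\to W\otimes H$ be the module map sending $\xi_{n\rho}$ to $\zeta$. Suppose that $v_\rho\otimes\zeta$ is represented by $y=yP_{(n+1)\rho}$. Then $y=(1\otimes\iota)\Pi$ on $V_\rho\otimes H_n$. The partial trace of $\Pi$ is a positive scalar, so a multiple of $\operatorname{tr}_{V_\rho}(y)$ represents $\zeta$.

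Since $v_\rho^{\otimes k}\otimes\zeta$ is represented for large $k$, downward induction shows that every singular vector of weight $n_0\rho$ is represented.

Replace $M$ by the corner defined by $P_{n_0\rho}$. Then
$$\operatorname{Mor}(\mathbb C,W)\to\operatorname{Hom}(H_0,W\otimes H)$$
is surjective for all $W$, where $\operatorname{Hom}$ denotes maps of $\epsilon$-modules. It is injective because $y^*y$ is scalar. This says precisely that restriction $\mathcal A\to L(H_0,H)$ is bijective. In particular $\mathcal B\cong L(H_0)$.

Compression to $H_0$ now defines an equivariant projection $\mathbb E_B:\mathcal A\to\mathcal B$, which preserves $\varphi$ by ergodicity. Let $a\in\mathcal B$ have level $s$, and put $b=\mathbb E_B(a^*)$. The KMS condition, used twice, gives
$$\varphi(aa^*)=s\varphi(a^*a)=s\varphi(ba)=\varphi(ab).$$
Also $\mathbb E_B((a^*-b)^*(a^*-b))=\mathbb E_B(aa^*)-ab$. So $a^*=b\in\mathcal B$.

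Thus $\mathbb E_B$ extends to the $\varphi$-preserving expectation onto $B$. The vector state of $\xi$ is $\varphi(p\,\cdot)/\varphi(p)$, and it factors through $\mathbb E_B$. Hence $p\in B$. Since $pH\subseteq H_0$, we have $pap=p\mathbb E_B(a)p$. ∎

**Proposition 3.4.** *If $\epsilon$ is non-degenerate, then $zM$ is of type I. If it is degenerate, then $B$ contains a quantum flag manifold.*

*Proof.* In the non-degenerate case, the weights of the non-zero central elements $\epsilon_{ij}$ generate a finite index subgroup of $\Lambda$. So $C$ is finite over its centre, and $zM$ is of type I.

Suppose that row $j$ vanishes. Let $H^\circ$ be the highest weight module of highest weight $0$ over $\mathbb C$, for the diagonal datum with entry $0$ at $j$ and $1$ elsewhere. By [DCN15, §2], the $U_q$-module $\mathcal F$ generated by the operators $k_{-2n\omega_j}$ on $H^\circ$, for $n\ge0$, is the coordinate $*$-algebra of a quantum flag manifold.

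Let $\mathcal K\subseteq H_0$ be generated from $C\xi$ by the $e_i^*$ with $i\ne j$. On $\mathcal K$ put $x_i=e_i$ for $i\ne j$, and $x_j=0$. The operators $e_i\otimes1+k_i\otimes x_i$ on $H^\circ\otimes\mathcal K$ satisfy (0.1). The product of the two highest weight vectors therefore generates a copy of $H_0$. This copy is preserved by $k_{-2\omega_j}\otimes1$, hence by $\mathcal F\otimes1$.

We obtain a unital equivariant $*$-homomorphism $\mathcal F\to\mathcal B$. It preserves the invariant states, so it extends to an embedding of von Neumann algebras. ∎

This proves Theorem 2.

## 4. Rigidity in higher rank

In this section $G$ has rank at least two, and $B\subseteq M$ is as in Proposition 3.3, with $\epsilon$ non-degenerate. We define $\mathcal B_i$ in the same way as $\mathcal A_i$. Each leaf $y$ of $B$ has its own module $H_y$ and datum $\epsilon(y)$.

### 4.1. Crossing a wall

For a dominant weight $\omega$ fixed by $\tau$, let $a_\omega$ be the operator $k_{-2\omega}$ on $H_0$. These operators play the role of the leading minors in [DCMo24].

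**Lemma 4.1.** *We have $a_\omega\in\mathcal B$. On each $H_y$, it acts as a non-zero real multiple of $k_{-2\omega}$. The data $\epsilon(y)$ and $\epsilon$ have their non-zero entries in the same positions. If $\tau\alpha_j=\alpha_j$, then $\epsilon_{jj}(y)$ has the sign of $\epsilon_{jj}a_{2\rho-\alpha_j}y$.*

*Proof.* The operator $a_\omega$ is $C$-linear. As in [JL92],
$$E_i^n\rhd a_\omega=\prod_{t=0}^{n-1}\big(1-q_i^{2t}q^{-2(\omega,\alpha_i)}\big)\,e_i^na_\omega .$$
This vanishes for large $n$, and the same holds for $E_i^*$. So $a_\omega$ generates an integrable module, which is finite-dimensional.

In $\mathcal B$ we have $a_\omega b=(K_{-2\omega}\rhd b)a_\omega$. By (L2), $a_\omega$ acts on $H_y$ as a multiple of $k_{-2\omega}$. The kernel of $\mathcal B$ on $H_y$ is a $U_q$-stable ideal by (0.2), so it is zero by ergodicity. The multiple is therefore non-zero.

Finally, (0.1) expresses $\kappa_{ij}a_\rho^2$ as a fixed polynomial in $a_\rho$, $E_i\rhd a_\rho$ and $E_j^*\rhd a_\rho$. So the same element of $\mathcal B$ represents it on $H_0$ and on $H_y$. For $i=j$ fixed by $\tau$, this element is $\epsilon_{jj}a_{2\rho-\alpha_j}$. ∎

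**Lemma 4.2.** *Let $y$ be a leaf of $B$.*

1. *If $\epsilon_{ii}(y)\ge0$, then $y$ is $\mathbb S_i$-invariant.*
2. *Suppose that $\epsilon_{ii}(y)<0$. Let $f$ be a $\sigma$-invariant minimal projection of $B^{\mathbb L_i}$ with $fy\ne0$. Then*
$$f\mathcal B_if=\mathcal P\otimes\mathcal Q,$$
*where $\mathcal P\cong L(W)\cong L(W')$ is a Podleś sphere as in (R2), and $\mathcal Q$ consists of the $\mathbb S_i$-invariants. The central support of $f$ is an $\mathbb S_i$-invariant sum $y+y'$ of two leaves. If $\tau\alpha_j=\alpha_j$, then*
$$\operatorname{sgn}\epsilon_{jj}(y')=(-1)^{\langle\alpha_j,\alpha_i^\vee\rangle}\operatorname{sgn}\epsilon_{jj}(y). \tag{4.1}$$

*Proof.* (1) Decompose $H_y$ into irreducible highest weight modules $W$ for $e_i,e_i^*,k_i$. Compression $\mathcal B_i\to L(W)$ is equivariant. So $\mathbb E_i(x)$ compresses to the value of the invariant state of $L(W)$ on the compression of $x$. By (R1), this extends by normality to $x=y$. Hence $\mathbb E_i(y)\ge y$, and applying $\varphi$ gives equality.

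(2) Here $\tau\alpha_i=\alpha_i$. If $\omega\perp\alpha_i$, then $a_\omega$ is $\mathbb L_i$-invariant, so it is scalar on $f$. Taking $\omega=2\omega_i-\alpha_i$ shows that $a_{\omega_i}$ is a multiple of $k_i^{-1}$ on $fH_y$.

The average $\mathbb E_i(a_{\omega_i}f)$ is also scalar on $f$. The last formula in (R2) is strictly monotone in $n$, so $fH_y$ is a multiple of a single module $W$.

As in Lemma 4.1, the algebra $f\mathcal B_if$ acts faithfully on $fH_y$. The subalgebra $\mathcal P$ generated by the $\mathbb S_i$-translates of $a_{\omega_i}f$ acts as $L(W)\otimes1$. Each $x\in f\mathcal B_if$ acts as a finite sum $\sum b_u\otimes m_u$, with the $b_u\in L(W)$ orthonormal for the invariant state. Then
$$1\otimes m_u=\mathbb E_i(b_u^*x). \tag{4.2}$$
This proves the factorisation, and $\varphi$ is a product state for it.

The torus $T$ acts ergodically on $\mathcal Q''$. So by (R2), $fBf$ has exactly two leaves. The central support of an invariant projection is invariant.

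The element $a_{\omega_i}$ changes sign from $y$ to $y'$, while $a_\omega$ does not for $\omega\perp\alpha_i$. Lemma 4.1 now gives (4.1). ∎

### 4.2. A rank two obstruction

**Lemma 4.3.** *Let $i,j$ be adjacent nodes, and put $r=-\langle\alpha_j,\alpha_i^\vee\rangle$. Let $\mathcal K$ be a pre-Hilbert space graded by weights and levels, with finite-dimensional components and levels bounded above. Let $x_i,x_j$ be homogeneous operators of weights $\alpha_i,\alpha_j$ which raise levels and satisfy*
$$x_ax_b^*-q^{-(\alpha_a,\alpha_b)}x_b^*x_a=\delta_{ab}\frac{\eta_a-\epsilon_ak_a^2}{1-q_a^2},\qquad a,b\in\{i,j\},$$
*with real $\epsilon_a,\eta_a$. If $\epsilon_i,\eta_i<0$ and $(-1)^r\epsilon_j\eta_j>0$, then $x_i=0$.*

*Proof.* Write $q$ for $q_i$, also in $q$-numbers. Put $X_a=k_a^{-1/2}x_a$. After rescaling $X_a$ and $k_a$ by positive constants, we may assume that $\epsilon_a,\eta_a\in\{\pm1\}$ and
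$$[X_a,X_b^*]=\delta_{ab}\frac{\eta_ak_a^{-1}-\epsilon_ak_a}{q^{-1}-q}.$$
The space $\mathcal K$ is generated by weight vectors killed by $X_i$ and $X_j$. Let $v$ be such a unit vector, with $k_iv=q^{-s}v$ and $k_jv=q^tv$. Put
$$A(t)=\frac{\eta_jq^{-t}-\epsilon_jq^t}{q^{-1}-q}.$$
Then $\|X_i^*v\|^2=[s]$ and $\|X_j^*v\|^2=A(t)$. Likewise, $s\ge0$ on every weight vector killed by $X_i$, and $A\ge0$ on every weight vector killed by $X_j$.

*Suppose that $r$ is odd.* Then $\eta_j=1$ and $\epsilon_j=-1$, so $A(t)>0$. We compute
$$\|X_i^*X_j^*v\|^2=[s-r]A(t),\quad \|X_j^*X_i^*v\|^2=[s]A(t+r),\quad \langle X_i^*X_j^*v,X_j^*X_i^*v\rangle=[s]A(t).$$
Thus $s\ge r$, and the Cauchy–Schwarz inequality gives $[s]A(t)\le[s-r]A(t+r)$. But $[s]>q^{-r}[s-r]$ and $A(t+r)<q^{-r}A(t)$. Hence $\mathcal K=0$.

*Suppose that $r=2$.* Assume that $s>0$. The vectors $X_i^{*n}v$ are non-zero and killed by $X_j$, so $A(t+2n)\ge0$ for all $n$. This forces $\epsilon_j=\eta_j=1$ and $A(t)=[t]$. The vector $X_j^{*n}v$ with $n=\lceil t/2\rceil$ is non-zero and killed by $X_i$, so $s\ge t$.

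If $s>1$, the vector
$$w=\frac{X_j^*X_i^{*2}v}{[s+1]}-\frac{[2]X_i^*X_j^*X_i^*v}{[s]}+\frac{X_i^{*2}X_j^*v}{[s-1]}$$
is killed by $X_i$. Hence $\|w\|^2=[s+1]^{-1}\langle X_jw,X_i^{*2}v\rangle$. This is a positive multiple of
$$\frac{[t+4]}{[s+1]}-\frac{[2][t+2]}{[s]}+\frac{[t]}{[s-1]}=\frac{[2][t-2s+2]}{[s-1][s][s+1]}.$$
So $t\ge2s-2$ whenever $s>1$.

Since $\epsilon=\eta$, the relations are preserved by the coproduct $X_a\otimes k_a^{-1/2}+k_a^{1/2}\otimes X_a$. Applying the last inequality to $v^{\otimes n}$ for large $n$ gives $t\ge2s$, a contradiction.

Thus $s=0$ and $X_i^*v=0$. Also $X_j^*v=0$, since this vector is killed by $X_i$ and has $s=-2$. So $x_i=0$. ∎

### 4.3. The structure theorem

Call a leaf $y$ of $B$ *full* if $yMy=yB$. By Proposition 3.3, the leaf $y_0$ containing $p$ is full.

**Proposition 4.4.** *In Lemma 4.2(2), if $y$ is full, then so is $y'$.*

*Proof.* Since $y$ is full, it lies under a leaf $z$ of $M$. Let $e_a$ and $\kappa_{ab}$ be the operators of Proposition 3.2 on $H=H_z$.

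The corresponding operators of $y$ and $y'$ are affiliated with $yB$ and $y'B$, so they act on $(y+y')H$. Denote them there by $e_a'$ and $\kappa'_{ab}$. On finitely many components of $H$ they agree with elements of $\mathcal B$.

Put $x_a=e_a-e_a'$. Both terms implement $E_a$ on $\mathcal B$, so $k_a^{-1}x_a$ intertwines the action of $\mathcal B$. It therefore preserves $yH$ and $y'H$, and it commutes with the primed operators. The cross terms in (0.1) cancel, and we obtain
$$x_ax_b^*-q^{-(\alpha_a,\alpha_b)}x_b^*x_a=\frac{\kappa'_{ab}-\kappa_{ab}}{1-q_a^2}. \tag{4.3}$$

A $\sigma$-invariant minimal projection of $yB^T$ is minimal in $M^T$, so its range lies in a single level. As $x_a$ preserves this range and raises levels, it vanishes on it, and hence on $yH$. So $\epsilon(z)$ and $\epsilon(y)$ have the same non-zero positions and the same diagonal signs.

We claim that $x_i=0$ on $y'H$ as well. Let $\mathcal K\subseteq y'H$ be the range of a $\sigma$-invariant minimal projection of $y'B^T$. It generates $y'H$ over $\mathcal B$. On $\mathcal K$, each $\kappa'_{ab}$ is a multiple of a unitary, and each $\kappa'_{aa}$ is a real scalar. Choose a neighbour $j$ of $i$.

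- If $\tau\alpha_j=\alpha_j$, the claim follows from (4.1), (4.3) and Lemma 4.3.
- If $\tau\alpha_j=\alpha_{j'}$ with $j'\ne j$, then (4.3) gives $x_jx_j^*=q_j^{-2}x_j^*x_j$. Since $x_j$ is locally nilpotent, it is zero. So $\kappa_{jj'}=\kappa'_{jj'}$ on $\mathcal K$, which makes $k_jk_{j'}$ scalar there. As $(\alpha_i,\alpha_j+\alpha_{j'})\ne0$, we get $x_i=0$.

Now take $f,\mathcal P,W,W'$ as in Lemma 4.2. We may assume that $W$ and $W'$ have different parameters. Indeed, the parameters agree only when $X=-q_i^{-2}$. In that case we amplify $B\subseteq M$ by $V_{\omega_i}$ and choose $f$ with parameter $q_i^2X$, which does not affect fullness.

By the claim, $fH=yfH\oplus y'fH$ is the isotypic decomposition for $e_i,e_i^*,k_i$, with types $W$ and $W'$.

Let $\mathcal N$ be the kernel of $\mathbb E_B$ on $f\mathcal A_if$. Fullness gives $y\mathcal Ny=0$. We also note:

$(*)$ A positive $\mathbb L_i$-invariant element $n\in fMf$ with $yny=0$ is zero.

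This holds because $\mathbb E_B(n)$ is a multiple of $f$.

Suppose first that $y'H=0$. Then each homogeneous $x\in\mathcal N$ vanishes on $H$. By (0.2), so does $\mathbb E_i(x^*x)$, and $(*)$ gives $x=0$. So $fMf=fBf$, and $y'$ is full.

Suppose now that $y'H\ne0$. A homogeneous $\mathbb S_i$-invariant $n\in\mathcal N$ preserves the isotypic decomposition. So $ny=yny=0$, and $n=0$ by $(*)$. Thus $\mathcal N$ contains no non-zero $\mathbb S_i$-invariants. Formula (4.2), applied to compressions to $y'fH$, then shows that $zy'\mathcal Ny'=0$. By normality,
$$zy'xy'=zy'\mathbb E_B(x),\qquad x\in fMf.$$
Take $x=(1-z)f$. The element $\mathbb E_B(1-z)$ is central and $T$-invariant, so it is scalar on $y'$. The displayed identity makes this scalar zero, so $y'\le z$. The same identity now says that $y'$ is full. ∎

**Theorem 4.5.** *The algebra $B$ is the sum of $n\le2^l$ leaves, all of them full, and $\mathbb E_B(x)\ge x/n$ for all positive $x\in M$. Moreover, $M$ is a finite sum of type I leaves, and each irreducible $V$ has multiplicity at most $n\dim V$ in $M$.*

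*Proof.* Start from $y^{(0)}=y_0$. By Lemma 4.2 and Proposition 4.4, we can choose inductively an $\mathbb S_{i_k}$-invariant projection $y^{(k)}\ge y^{(k-1)}$ which is a sum of at most $2^k$ full leaves. Then
$$\mathbb E_{i_l}\cdots\mathbb E_{i_1}(y_0)\le y^{(l)}.$$
By Proposition 1.2 for the reversed word, the left-hand side is the convolution of $y_0$ with a faithful normal state on $L^\infty(G_q)$. It therefore has the same support as the Haar average $\varphi(y_0)1$. So $y^{(l)}=1$.

It follows that $\mathbb E_B(x)=\sum_yyxy\ge x/n$ for $x\ge0$. Each $yMy=yB$ is of type I, by Lemma 4.1 and Proposition 3.4. Hence $M$ is a sum of at most $n$ leaves of type I.

Singular vectors of $V\otimes H_0$ are determined by their components in $V\otimes C\xi$. So the unit of $B_V$ is a sum of at most $\dim V$ minimal invariant projections. By the index inequality, each of these splits into at most $n$ minimal invariant projections of $M_V$. Therefore $\dim\operatorname{Mor}(\mathbb C,V)\le n\dim V$, which is the multiplicity bound for the dual of $V$. ∎

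*Proof of Theorem 3.* If $M$ is not of type III, it has a leaf by Theorem 2.2. A degenerate leaf gives the second alternative, by Proposition 3.4. A non-degenerate leaf gives the third, by Theorem 4.5.

It remains to check the last assertion for an arbitrary non-degenerate orbit $L(H_0)$. The weight spaces of $H_0$ are finite-dimensional, so $L(H_0)$ is a $*$-algebra with trivial invariants. It acts boundedly by [DCMo24, §3.2]. Let $B$ be its completion, and let $\psi$ be the vector state of the generator $\xi$.

Compressing to the rank one module generated by $\xi$ and using (R1) and (R2), we get $\psi\le c\,\psi\circ\mathbb E_i$ for every $i$. So $\psi\le c^l\,\psi\circ\mathbb E_{i_1}\cdots\mathbb E_{i_l}$, and $\psi$ is normal by Proposition 1.2. Hence $B$ acts normally on $\overline{H_0}$.

The top eigenspace of $a_\rho$ is $\overline{C\xi}$, and $B^T$ compresses to scalars on it. So $B$ has a leaf, which is non-degenerate by the proof of Lemma 4.1. Theorem 4.5 applies to this leaf. The stated properties are preserved by Morita equivalence and by extensions of finite index, up to the constant in the multiplicity bound. ∎
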